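# Whitehead lemmas and deformation rigidity for rational vertex operator algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a strongly rational vertex operator algebra and $W$ an ordinary module. We prove that every derivation $V\to W$ is the zero mode of a vector of $W$, and that every square-zero extension of $V$ by $W$ splits. For $W=V$, self-duality is not needed. This proves the deformation rigidity conjecture for strongly rational vertex operator algebras. It also shows that each of them is defined over a number field, and that there are only countably many.

## 1. Introduction

Throughout, $V$ is a simple, rational, $C_2$-cofinite vertex operator algebra of CFT type over $\mathbb C$, of central charge $c$. It is *strongly rational* if it is also self-dual. Put $T=L(-1)$. For an ordinary module $W$, $w\in W$ and $a\in V$, set
$$Y(w,z)a=e^{zT}Y(a,-z)w=\sum_n w_na\,z^{-n-1}.$$

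A *derivation* $D:V\to W$ is a linear map with $D(a_nb)=(Da)_nb+a_nDb$. It kills $\mathbf 1$ and commutes with $T$. For each $h\in W$, the zero mode $h_0$ is a derivation.

A *square-zero extension* of $V$ by $W$ is a surjection $E\to V$ of graded vertex algebras with kernel $W$, such that $W_nW=0$ for all $n$ (all products of two elements of $W$ vanish). The induced module structure, translation operator and grading on $W$ must be the given ones. No conformal vector in $E$ is assumed.

By [Hu4], $H^1(V,W)$ is the space of grading-preserving derivations, and $H^2_{1/2}(V,W)$ classifies square-zero extensions. In particular, $H^2_{1/2}(V,V)$ classifies first-order deformations.

### Previous results

* Han [Ha2] proved that $h\mapsto h_0$ is an isomorphism from $V_1$ onto the derivations $V\to V$ that kill $\omega$. By Dong and Griess [DG], the inner automorphisms then form the identity component of $\operatorname{Aut}(V)$. An earlier preprint [Ha1] states the surjectivity without $C_2$-cofiniteness. Both papers concern only $H^1(V,V)$.
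* Huang and Qi [HQ] conjectured that derivations with arbitrary coefficients are zero modes. Qi [Q] proved this for $\mathbb N$-graded modules over lattice algebras, minimal models and affine algebras at positive integral level. He expected it to hold for derivations of every degree.
* The deformation rigidity conjecture states that $H^2_{1/2}(V,V)=0$ for strongly rational $V$. It was known for particular families. These include affine algebras at positive integral level (Linshaw and Qi [LQ]) and Virasoro minimal models (Popov and Rastelli [PR]).

### New results

**Theorem 1.1.** *Let $W$ be an ordinary $V$-module. Assume that $V$ is self-dual, or that $W$ is a direct sum of copies of $V$.*

1. *The map $h\mapsto h_0$ is an isomorphism from $W/(TW+\ker T)$ onto the space of all derivations $V\to W$. In particular, $H^1(V,W)\cong W_1/TW_0$.*
2. *Every square-zero extension of $V$ by $W$ splits. That is, $H^2_{1/2}(V,W)=0$.*

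Han's theorem [Ha2] is the case $W=V$, degree zero, of part (1). The general coefficients in (1), all of (2), and the following corollaries are new.

**Corollary 1.2 (rigidity).** *Every graded deformation of $V$ over a local Artinian $\mathbb C$-algebra with residue field $\mathbb C$ is trivial.*

**Corollary 1.3 (Wedderburn–Malcev theorem).** *Let $E$ be a vertex operator algebra and $J$ a nilpotent ideal with $E/J$ strongly rational. Then $E\to E/J$ has a section as a map of graded vertex algebras. Any two sections are conjugate by a product of automorphisms $\exp(h_0)$ with $h\in J_1$.*

**Corollary 1.4.** *$V$ has a form over a number field. Up to isomorphism, there are only countably many simple, rational, $C_2$-cofinite vertex operator algebras of CFT type.*

We do not remove $C_2$-cofiniteness, and we do not treat the non-symmetric bimodules allowed in [HQ].

### Method

A derivation or an extension gives linear relations among the integrals of a genus-one two-point function along one cycle. Modular invariance transfers these relations to a crossing cycle. When the torus degenerates, that cycle becomes a path from $0$ to $\infty$, and the relations produce a functional with a logarithmic singularity. From this functional we read off the vector $h$, or the splitting.

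Passing to the limit requires a bound on poles in $q$. In part (1) the bound comes directly from $C_2$-cofiniteness. In part (2) it needs the finiteness theorem of Section 6.

The idea of combining traces with an inserted operator and modular forms comes from [Ha2], although we use no result of [Ha1] or [Ha2]. The relations in Section 5 are modelled on the chiral chain complex of van Ekeren and Heluani [vEH]. We also adapt three ideas of Li: his $\Delta$-operator [Li2], his proof that regularity implies $C_2$-cofiniteness [Li3], and his regular representations [Li4].

## 2. Preliminaries

### 2.1 Conventions

"Module" means weak module. We write $T$ and $H$ for translation and grading operators. On $V$-modules they are $L(-1)$ and $L(0)$. Auxiliary graded vertex algebras may have infinite-dimensional weight spaces and no conformal vector. Let $\chi\in V^*$ be the coefficient of $\mathbf 1$.

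By [ABD], $V$ is *regular*: every module is a direct sum of irreducible ordinary modules. Moreover, $M/\operatorname{span}\{a_{-2}m\}$ is finite dimensional for irreducible $M$. There are finitely many irreducible modules, and their weights are rational [DLM].

A *$T$-module* over a vertex algebra $F$ is a module $M$ with an operator $T$ such that $[T,Y(a,z)]=\partial_zY(a,z)$. Then $F\oplus M$ is a vertex algebra with square-zero ideal $M$ [Li1]. Any module $M$ induces a $T$-module $M[T]=\mathbb C[T]\otimes M$, in which $a_nT=Ta_n+na_{n-1}$.

We use the coordinates $x=e^\xi=1+z$. For a graded vertex algebra put
$$Y[a,\xi]=Y(e^{\xi H}a,e^\xi-1)=\sum_j a[j]\xi^{-j-1},\qquad a\langle f\rangle=\operatorname{Res}_\xi f(\xi)Y[a,\xi].$$
By a change of variable [Z], these operators define a vertex algebra with translation operator $T+H$. Modules and intertwining operators transform in the same way. In particular,
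$$[b\langle g\rangle,Y[a,\xi]]=\sum_{j\ge0}\frac{g^{(j)}(\xi)}{j!}Y[b[j]a,\xi].\tag{2.1}$$

Suppose the weights are bounded below and a weight-two vector $\omega$ satisfies $\omega_0=T$ and $\omega_1=H$. Then $\omega[1]$ is $H$ plus weight-lowering terms, so it is diagonalizable. By (2.1) it grades the bracket operations. We call this grading the *bracket degree*.

Let $\mathcal L=\mathbb C[x^{\pm1},\ell]$ be the commutative vertex algebra with $Tx=1$ and $T\ell=x^{-1}$. Thus $\ell$ stands for $\log x$.

### 2.2 Reduction to degree zero

**Lemma 2.1.** *Let $W$ be an ordinary $V$-module.*

1. *A vector $u\in W$ satisfies $u_0V=0$ if and only if $u\in TW+\ker T$.*
2. *A homogeneous derivation $D:V\to W$ of degree $d\ne0$ is a zero mode. If $d=0$, then $D\omega\in T^2W_0$.*

*Proof.* (1) The "if" part follows from $Y(Tu,z)=\partial_zY(u,z)$. Conversely, let $u$ have weight $n$ and $u_0V=0$. The derivation
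$$a\mapsto(u\otimes\ell)_0a=\sum_{j\ge1}u_ja\otimes T^j\ell/j!$$
from $V$ to $W\otimes\mathcal L$ takes values in $W[x^{\pm1}]$. Its graph is therefore a homomorphism $V\to V\oplus W[x^{\pm1}]$. The target acts on $V\oplus W$, with $w\otimes f$ acting as $f(z)Y(w,z)$.

This makes $V\oplus W$ a $V$-module extension of $V$ by $W$. In it, $L(-1)$ sends $\mathbf 1$ to
$$\operatorname{Res}_z\sum_{j\ge1}\frac{(-1)^{j-1}}{j}z^{-j}e^{zT}u_j\omega\equiv u_1\omega\equiv nu\pmod{TW}.$$
The extension splits, so $L(-1)$ kills $\mathbf 1+w$ for some $w\in W$. Hence $u\in TW$ if $n\neq0$. If $n=0$, skew symmetry gives $0=u_0\omega\in-Tu+T^2W$, so $u\in TW+\ker T$.

(2) Put $u=D\omega$. Then $u_0=[D,T]=0$ and $u_1=[D,H]=-dD$. By (1), $u\in Tu'+\ker T$ for some $u'$, so $dD=u'_0$. If $d=0$, apply the case $n\ne0$ above first to $u\in W_2$ and then to $u'\in W_1$. ∎

Since $V$ is finitely generated, every derivation is a finite sum of homogeneous ones. So Theorem 1.1(1) reduces to showing that derivations of degree zero are zero modes. Both parts of the theorem are additive in $W$. If $W$ is irreducible with non-integral weights, there is no nonzero derivation of degree zero, and the integral-weight part of an extension splits it.

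**In Sections 2.3–7, $W$ is irreducible with integral weights.** Put $U=W'$ if $V$ is self-dual, and $U=W=V$ otherwise. Fix a nonzero intertwining operator
$$\mathcal Y(w,z):U\to V((z))\qquad(w\in W).$$
In the first case it exists by the symmetries of fusion rules [FHL]. In the second case take $\mathcal Y=Y$. It makes $U\oplus V$ a module for $V\oplus W$.

### 2.3 Re-expansion

Call a family of series in $\mathbb C((z))$ *tame* if its members are expansions of elements of $\mathbb C[z^{\pm1},(1+z)^{-1}]$ whose pole orders at $-1$ and $\infty$ are uniformly bounded.

Let $M$ be a module over a vertex algebra $F$. Let $\mathcal D(M)$ consist of those $\theta\in M^*$ for which $\{\theta(Y(a,z)m)\}_{m\in M}$ is tame for each $a\in F$. Define $(Y^*(a,x)\theta)(m)$ by substituting $z=x-1$ in this rational function and expanding at $x=0$.

**Lemma 2.2.**

1. *$(\mathcal D(M),Y^*)$ is an $F$-module.*
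2. *Let $M_1,M_2,M_3$ be modules. Let $\mathcal X(r,z):M_2\to M_3((z))$, linear in $r\in M_1$, satisfy the Jacobi identity for intertwining operators. The derivative property is not assumed. Let $\mathcal Q$ consist of those $\theta\in\mathcal D(M_3)$ for which $\{\theta(\mathcal X(r,z)m)\}_m$ is tame for each $r$. Then $\mathcal Q$ is a submodule, and the re-expansion $\mathcal X^*(r,x):\mathcal Q\to\mathcal D(M_2)((x))$ satisfies the Jacobi identity.*

*Proof.* We give the argument for $\mathcal X$; taking $\mathcal X=Y$ proves (1). For $k$ large and independent of $m$,
$$(z_1-z_2)^k\theta(Y(a,z_1)\mathcal X(r,z_2)m)=(z_1-z_2)^k\theta(\mathcal X(r,z_2)Y(a,z_1)m).$$
The common value lies in $\mathbb C[[z_1,z_2]][z_1^{-1},z_2^{-1}]$. Multiply by $(1+z_1)^k(1+z_2)^k$. The left side then has bounded degree in $z_1$, and the right side has bounded degree in $z_2$, uniformly in $m$.

So both products are expansions of one rational function. Its poles lie on $z_i=0,-1,\infty$ and $z_1=z_2$, and their orders are bounded independently of $m$ except at $z_i=0$. Expanding one variable at $-1$ therefore gives coefficients that are tame in the other. This proves the assertions about domains and targets.

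Put $x_i=1+z_i$. The expansions of the rational function in $|x_2|\ll|x_1|\ll1$, in $|x_1|\ll|x_2|\ll1$, and in $|x_1-x_2|\ll|x_2|\ll1$ are the two products and the iterate of the starred operators. This gives the Jacobi identity. ∎

For homogeneous vectors, $\chi(Y(a,z)v)$ and $\chi(\mathcal Y(w,z)u)$ are monomials in $z$. Hence $\chi\in\mathcal D(V)$, $a_n\chi=0$ for $n\ge0$, and $\mathcal Y^*(w,x)\chi$ is regular at $x=0$. By the Jacobi identity,
$$\iota:W\to\mathcal D(U),\qquad \iota(w)=\mathcal Y^*(w,x)\chi\big|_{x=0}$$
is a module map. It is nonzero, because the coefficients of $\mathcal Y$ span the simple module $V$. By regularity we can fix a module map $p:\mathcal D(U)\to W$ with $p\iota=\mathrm{id}$.

## 3. Periods and their degeneration

### 3.1 Elliptic functions

Let $q=e^{2\pi i\tau}$ and $\Lambda_\tau=2\pi i(\mathbb Z+\mathbb Z\tau)$, with Weierstrass functions $\wp,\zeta$ and invariants $g_2,g_3$. Using $q$-expansions, put
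$$A=\mathbb C[g_2,g_3]\subset R=\mathbb C[[q]]\subset K=\mathbb C((q)).$$
The field $K$ is an injective $A$-module. Subscripts $R$ and $K$ denote extension of scalars.

Let $\mathcal O=A[\wp,\wp']\subset A((\xi))$ and $\mathbb S=\{0,-2,-3,\dots\}$. Rescaling $1,\wp,\wp',\wp'',\dots$ gives an $A$-basis
$$f_j=\xi^j+\text{higher powers}\qquad(j\in\mathbb S).$$
Grade $\mathcal O$ by $\deg f_j=-j$, $\deg g_2=4$ and $\deg g_3=6$. Tensor products such as $W\otimes\mathcal O\otimes U$ are graded by this degree plus the bracket degrees.

Let $\Omega=\zeta(\xi-\eta)-\zeta(\xi)+\zeta(\eta)$, which is elliptic in both variables. Let $\mathcal O^{(2)}$ be the span of the functions $g(\xi)f(\eta)$ and $f(\eta)\Omega$, for $f,g\in\mathcal O$. Each $\phi\in\mathcal O^{(2)}$ has Laurent expansions
$$\phi=\sum_j\phi_j^0(\eta)(\xi-\eta)^j=\sum_j\phi^1_j(\xi)\eta^j=\sum_j\phi^2_j(\eta)\xi^j$$
along $\xi=\eta$, $\eta=0$ and $\xi=0$. All coefficients lie in $\mathcal O$, because $\zeta'=-\wp$. On any module the Jacobi identity reads
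$$\sum_j(a[j]b)\langle\phi_j^0\rangle=\sum_ja\langle\phi^1_j\rangle b[j]-\sum_jb\langle\phi_j^2\rangle a[j].\tag{3.1}$$
For $\phi=f(\eta)\Omega$ we have $\phi^0_{-1}=f$, and $\phi_j^0=0$ for $j<-1$.

Let $\mathcal G=\mathbb C[x^{\pm1},(x-1)^{-1}]$. For $k\geq1$, let $\mathcal G_k$ be the subspace of functions vanishing to order at least $k$ at $0$ and $\infty$. For $g\in\mathcal G_k$ put $\hat g=\sum_{n\in\mathbb Z}g(q^nx)$. This function is elliptic with poles only on $\Lambda_\tau$. So it is a combination of the $f_j$ with coefficients holomorphic at $q=0$. Also $\hat g\equiv g\pmod{q^k}$ in $R((\xi))$.

### 3.2 Two-point functions

Let $M$ range over the irreducible $V$-modules. Let $\mathcal B\subset V^*$ be the image of $\bigoplus_M M'\otimes M$ under $b'\otimes b\mapsto\langle b',Y(\,\cdot\,,1)b\rangle$. Put
$$\Sigma=\{-2\pi<\operatorname{Im}\xi<0\},\qquad\Gamma=\mathbb R-\pi i,\qquad Z_M(v,\tau)=\operatorname{Tr}_Mo(v)q^{L(0)-c/24},$$
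where $o(v)$ is the weight-preserving mode. We use four published results.

**(A) Associativity and commutativity [Hu1].** Let $\beta\in\mathcal B$ correspond to $b'\otimes b\in M'\otimes M$. The series $\beta(\mathcal Y[w,\xi]u)$ converges near $0$ and continues to a holomorphic function $G_\beta(w,u)$ on $\Sigma$. For $\operatorname{Re}\xi<0$ it equals
$$\langle b',\mathcal Y_1(u,1)\mathcal Y_2(x^Hw,x)b\rangle,$$
for intertwining operators $\mathcal Y_1,\mathcal Y_2$ through an ordinary module, depending only on $M$. For $\operatorname{Re}\xi>0$ it is a similar product in the opposite order.

**(B) Genus-one convergence and duality [Hu2, §4].** The series
$$G_M(w,u;\xi,\tau)=\operatorname{Tr}_M\mathcal Y_1(u,1)\mathcal Y_2(x^Hw,x)q^{L(0)-c/24}$$
converges absolutely for $|q|<|x|<1$. It continues to a multivalued holomorphic function on $\{\xi\notin\Lambda_\tau\}$, with Laurent expansion $Z_M(\mathcal Y[w,\xi]u,\tau)$ at $\xi=0$. If $W=U=V$, it is elliptic in $\xi$ [Z].

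**(C) Modular invariance [Z, DLM].** There is a representation $\rho$ of $SL_2(\mathbb Z)$ such that, for $v$ of bracket degree $k$,
$$Z_M(v,\gamma\tau)=(\gamma_{21}\tau+\gamma_{22})^k\sum_{M_1}\rho(\gamma)_{MM_1}Z_{M_1}(v,\tau).$$

**(D) Nonvanishing [Hu3].** If $V$ is self-dual and $S\tau=-1/\tau$, then $\rho(S)_{VV}\neq0$.

For $M=V$, skew symmetry shows that we may take
$$\mathcal Y_2(w,x)v=Y(w,x)v\in W((x)),\qquad \mathcal Y_1(u,x)w=e^{xT}\mathcal Y(w,-x)u.$$
So $G_V$ is $2\pi i$-periodic on the strip $\log|q|<\operatorname{Re}\xi<0$.

By (A), $G_\beta(w,u)=O(e^{\nu_\beta|\operatorname{Re}\xi|})$ on $\Gamma$, with $\nu_\beta$ independent of $w$ and $u$. For $g\in\mathcal G$, the residue theorem gives
$$\begin{aligned}\beta(a\langle g\rangle v)={}&-\operatorname{Res}_{x=0}\,g\,\langle b',Y(v,1)Y(x^Ha,x)b\rangle\tfrac{dx}x\\&-\operatorname{Res}_{x=\infty}\,g\,\langle b',Y(x^Ha,x)Y(v,1)b\rangle\tfrac{dx}x.\end{aligned}\tag{3.2}$$
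Hence $\beta\circ a\langle g\rangle\in\mathcal B$. This functional vanishes for all $a$ if $g\in\mathcal G_k$ with $k$ large. By (2.1) and analytic continuation,
$$G_{\beta\circ a\langle g\rangle}(w,u)=G_\beta(w,a\langle g\rangle u)+\sum_{j\ge0}\frac{g^{(j)}}{j!}G_\beta(a[j]w,u),\tag{3.3}$$
where derivatives are taken in $\xi$.

### 3.3 The first period

For $f\in\mathcal O$ and $\log|q|<\operatorname{Re}\xi_0<0$, define
$$\Pi_1(w,f,u)=\frac{q^{c/24}}{2\pi i}\int_{\xi_0}^{\xi_0+2\pi i}f\,G_V(w,u)\,d\xi.$$
Write $a(x)=Y(x^Ha,x)$. For an operator $C:V\to W$, write $\operatorname{tr}(u;C)=\operatorname{Tr}_V\mathcal Y_1(u,1)Cq^{L(0)}$. Let $y=e^\eta$, and let CT denote the constant term in $x$ and $y$. Then
$$\Pi_1(w,f,u)=\operatorname{CT}f\operatorname{tr}(u;w(x)).$$

When an operator in $x$ stands to the left of an operator in $y$, we expand $\phi\in\mathcal O^{(2)}$ in the region $1>|x|>|y|>|q|$. There $\phi$ is a power series in $x,y/x,q/y$, and the trace is a lower-truncated Laurent series in the same variables. So the constant term is defined in $K$. For the opposite order we exchange $x$ and $y$. In a commutator, each term is expanded in its own region.

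**Lemma 3.1.** *Let $C(y)$ be a series of operators $V\to W$ whose coefficient of $y^n$ raises weight by $n$. For $a\in V$ and $\phi\in\mathcal O^{(2)}$,*
$$\operatorname{CT}\phi\operatorname{tr}(u;[C(y),a(x)])=\sum_j\operatorname{CT}\phi_j^2\operatorname{tr}(a[j]u;C(y)).\tag{3.4}$$
*The same holds with $x,y$ exchanged and $\phi^1_j$ in place of $\phi_j^2$. In particular, if $C$ preserves weights, then*
$$\operatorname{CT}f\operatorname{tr}(u;[C,a(x)])=\operatorname{tr}(a\langle f\rangle u;C).\tag{3.5}$$

*Proof.* In the term containing $C(y)a(x)$, use $a(x)q^{L(0)}=q^{L(0)}a(x/q)$ and cyclicity of the trace. Then replace $x$ by $qx$. Since $\phi$ is elliptic, the result has $a(x)$ to the left of $\mathcal Y_1(u,1)$, with $\phi$ expanded in $|y/q|>|x|>1>|y|$.

Now $\phi$ is a power series in $y$ and $q/y$ with coefficients in $\mathcal G$. The two terms use the expansions of these coefficients at $x=\infty$ and at $x=0$. By the Jacobi identity for $\mathcal Y_1$, applied coefficientwise, their difference is the residue at $x=1$. This is the right side of (3.4). ∎

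### 3.4 The crossing period

**Proposition 3.2.** *There are an integer $k_0$, an $R$-linear map*
$$\Pi:W\otimes\mathcal O_R\otimes U\to q^{-k_0}R,$$
*and constants $s_M$ with $s_V\ne0$, with the following properties.*

1. *If $\Pi_1$ vanishes on a graded subspace of $W\otimes\mathcal O\otimes U$, so does $\Pi$.*
2. *Let $\beta_0=\sum_Ms_M\operatorname{Tr}_{M_0}o(\cdot)$, where $M_0$ is the subspace of $L(0)$-weight zero. There is $k$ such that, for all $g\in\mathcal G_k$, $w$ and $u$, the coefficient of $q^0$ in $\Pi(w,\hat g,u)$ is $\int_\Gamma g\,G_{\beta_0}(w,u)\,d\xi$.*

*Proof.* Suppose first that $V$ is self-dual. Put $s_M=\rho(S)_{VM}$ and $G=q^{c/24}\sum_Ms_MG_M$. Take $\tau\in i\mathbb R_{>0}$, so that $\Sigma$ contains no lattice point.

Let $w,u$ be homogeneous, with bracket degrees summing to $d$. Comparing Laurent expansions by (B) and (C) gives
$$G_V(w,u;\xi/\tau,-1/\tau)=\tau^dq^{-c/24}G(w,u;\xi,\tau)\qquad(\xi\in\Sigma).$$
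The point $\xi/\tau$ lies in the strip where the left side is given by its trace. Hence $G$ is periodic on $\Sigma$ with period $2\pi i\tau=\log q$.

Let $\Pi_\tau(w,f,u)$ be the integral of $fG\,d\xi$ over one period along $\Gamma$, from left to right. On a homogeneous tensor, $\Pi_1$ evaluated at $-1/\tau$ is a nowhere vanishing function of $\tau$ times $\Pi_\tau$. So (1) holds with $\Pi_\tau$ in place of $\Pi$.

*Expansion in $q$.* Let $\mathcal H\subset\mathbb Q$ be the union of the sets $h_M+\mathbb N$, where $h_M$ is the lowest weight of $M$. For $\xi\in\Gamma$ with $q<|x|<1$, (B) gives an absolutely convergent series
$$G=\sum_{\lambda,\mu\in\mathcal H}c_{\lambda\mu}|x|^\lambda|q/x|^\mu.\tag{3.6}$$
The function $fG$ has an expansion of the same form. On compact subsets of $\Sigma$ and for small $q$, we also have a uniformly convergent expansion
$$G=\sum_{\mu\in\mathcal H}q^\mu G_{\beta_\mu},\qquad\beta_\mu=\sum_Ms_M\operatorname{Tr}_{M_\mu}o(\cdot).\tag{3.7}$$
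Indeed, $q^{c/24-h_M}G_M$ is holomorphic and $1$-periodic in $\tau$ there, by continuation from $\operatorname{Re}\xi<0$. Its Laurent coefficients in $q$ are holomorphic in $\xi$, so they are determined by their values for $\operatorname{Re}\xi<0$.

Split the period into the segments $|\operatorname{Re}\xi|\le1$ and $1+\log q\le\operatorname{Re}\xi\le-1$. Integrate termwise, using (3.7) on the first and (3.6) on the second. The nonzero differences $\lambda-\mu$ are bounded away from zero. So for small $q$ we get a convergent expansion
$$\Pi_\tau=\sum_{\mu\in\mathcal H}(c_\mu+d_\mu\log q)q^\mu.$$
Define $\Pi=\sum_{\mu\in\mathcal H\cap\mathbb Z}c_\mu q^\mu$. This is linear over convergent power series in $q$, and we extend it $R$-linearly. Its pole order is bounded, and it satisfies (1).

*Proof of (2).* Let $\nu=-\min\mathcal H\ge0$, and let $\epsilon$ be the least positive element of $\mathcal H$. Use (3.6) for $\operatorname{Re}\xi\le-1$, its translate by $\log q$ for $\operatorname{Re}\xi\ge1$, and (3.7) in between. We find $|G_{\beta_\mu}|\le Ce^{\nu|\operatorname{Re}\xi|}$ on $\Gamma$ for $\mu\le0$. On the period $|\operatorname{Re}\xi|\le\frac12|\log q|$ we also find
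$$\Big|G-\sum_{\mu\le0}q^\mu G_{\beta_\mu}\Big|\le Cq^\epsilon e^{(\nu+\epsilon)|\operatorname{Re}\xi|}.$$
On the same period $\hat g-g=O(q^{k/2})$, while $g=O(e^{-k|\operatorname{Re}\xi|})$ on $\Gamma$. So if $k$ is large in terms of $\nu$,
$$\Pi_\tau(w,\hat g,u)=\sum_{\mu\le0}q^\mu\int_\Gamma g\,G_{\beta_\mu}(w,u)\,d\xi+O(q^\epsilon).$$
This proves (2).

*The case $W=U=V$ without self-duality.* Let $\gamma\tau=\tau/(\tau+1)$. By Cayley–Hamilton, the identity matrix is a combination of positive powers of $\rho(\gamma)$. Choose $n\ge1$ with $\rho(\gamma^n)_{VV}\ne0$, and define $G$ using $s_M=\rho(\gamma^n)_{VM}$.

Now $fG$ is elliptic with one pole modulo $\Lambda_\tau$, so it has no residue and its periods are additive. The substitution $(\xi,\tau)\mapsto(\xi/(n\tau+1),\gamma^n\tau)$ turns $\Pi_1$ into a nonvanishing multiple of the period along $2\pi i(n\tau+1)$. We therefore replace $\Pi_\tau$ by
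$$\Pi_\tau-\frac1n\int_{-1}^{-1+2\pi i}fG\,d\xi.$$
The extra term is a series in the $q^\mu$, $\mu\in\mathcal H$. For $f=\hat g$ it is $O(q^\epsilon)$, because for $\mu\le0$ the function $gG_{\beta_\mu}$ is a power series in $x$ without constant term. The rest of the proof is unchanged. ∎

### 3.5 Passing to genus zero

Let $F\to V$ be a surjection of graded vertex algebras. Let $P\to U$, $m\mapsto\bar m$, be a surjection of $F$-modules with kernel $N$. We consider two situations.

* **(I)** $F=J=V$, $P=U$, $N=0$, and $\delta:V\to W$ is a derivation of degree zero.
* **(II)** $J=\ker(F\to V)$, and $\delta:J\to W$ is a graded $F$-module map.

**Proposition 3.3.** *Let $\Phi:P_R\to K$ be $R$-linear with values of bounded pole order. Suppose that for all $a\in F$, $r\in J$, $m\in P$ and $f\in\mathcal O$,*
$$\Phi(a\langle f\rangle N)=0,\qquad\Phi(r\langle f\rangle m)=\Pi(\delta r,f,\bar m).\tag{3.8}$$
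*Then there is $\Psi\in P^*$ such that $\Psi|_N\in\mathcal D(N)$ and, for each $r\in J$, the family*
$$\big\{\Psi(Y(r,z)m)-\log(1+z)\,\chi(\mathcal Y(\delta r,z)\bar m)\big\}_{m\in P}\tag{3.9}$$
*is tame.*

*Proof.* Say that $\Psi\in P^*$ *attains* $\beta\in\mathcal B$ if there is $k$ such that, for all $f\in\mathcal G_k$ and all $a,r,m$,
$$\Psi(a\langle f\rangle N)=0,\qquad\Psi(r\langle f\rangle m)=\int_\Gamma f\,G_\beta(\delta r,\bar m)\,d\xi.$$
The attained functionals form a vector space. By Proposition 3.2(2) and the congruence $\hat f\equiv f\pmod{q^k}$, the coefficient of $q^0$ in $\Phi$ attains $\beta_0$.

We claim that if $\Psi$ attains $\beta$, then $\beta\circ b\langle g\rangle$ is attained for all $b\in F$ and $g\in\mathcal G$. In case (II), (2.1) and (3.3) show that $\Psi\circ b\langle g\rangle$ attains it.

In case (I), the same computation of $\Psi(b\langle g\rangle r\langle f\rangle u)$ leaves the extra term
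$$\sum_j\int_\Gamma f\frac{g^{(j)}}{j!}G_\beta((\delta b)[j]r,u)=-\sum_j\int_\Gamma g\frac{f^{(j)}}{j!}G_\beta(r[j]\delta b,u)=\int_\Gamma g\,G_\beta(\delta b,r\langle f\rangle u).$$
The first equality is skew symmetry and integration by parts. The second is (3.3), since $\beta\circ r\langle f\rangle=0$. Extend $\int_\Gamma$ arbitrarily to a linear functional $\int^*$ on all functions on $\Gamma$. Then
$$u\mapsto\Psi(b\langle g\rangle u)-\int^*g\,G_\beta(\delta b,u)$$
attains $\beta\circ b\langle g\rangle$. This proves the claim.

A function $g\in\mathcal G$ can have any prescribed expansion at $0$ to finite order while vanishing to high order at $\infty$. So by (3.2), the elements of $\bigoplus M'\otimes M$ with attained image form a submodule for the action of $V$ on the second factors. It contains $\sum s_M\mathrm{id}_{M_0}$, hence also the $V$-isotypic component $s_V\,\chi\otimes\mathbf 1$. Thus some $\Psi$ attains $-\chi$.

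The function $G_\chi$ belongs to $\mathcal G$. For $g\in\mathcal G_1$, integrating $\xi g$ around the strip $|\operatorname{Im}\xi|\le\pi$ gives $\int_\Gamma g\,d\xi=-\operatorname{Res}_{\xi=0}\xi g$. Hence
$$\operatorname{Res}_\xi f\cdot\big(\Psi(Y[r,\xi]m)-\xi\,\chi(\mathcal Y[\delta r,\xi]\bar m)\big)=0\qquad(f\in\mathcal G_k).$$
Take $f=x^k(x-1)^{-j}$ with $j\ge2k$. It follows that each series in (3.9), multiplied by $(1+z)^{k+\operatorname{wt}r-1}$, is a Laurent polynomial of degree less than $2k$. So (3.9) is tame. The same argument gives $\Psi|_N\in\mathcal D(N)$. ∎

## 4. Proof of Theorem 1.1(1)

Let $D:V\to W$ be a derivation of degree zero. By Lemma 2.1, $D\omega=T^2v$ with $v\in W_0$.

**Step 1: the functional.** Let $\mathcal K$ be the kernel of the graded map
$$V\otimes\mathcal O\otimes U\to U\otimes A,\qquad a\otimes f\otimes u\mapsto a\langle f\rangle u.$$
For $h\in W$ we have $[D,a(x)]=(Da)(x)$ and $[o(h),a(x)]=(h[0]a)(x)$. So by (3.5), $\Pi_1$ vanishes on
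$$(D\otimes1\otimes1)\mathcal K+\sum_{h\in W}(h[0]\otimes1\otimes1)\mathcal K.$$
This space is graded. Indeed, $D\omega=(T+H)(Tv-v)$, so $[\omega[1],D]=(Tv-v)[0]$. By Proposition 3.2(1), $\Pi$ vanishes on it.

Since $K$ is an injective $A$-module, there is an $R$-linear $\Phi:U_R\to K$ with $\Phi(a\langle f\rangle u)=\Pi(Da,f,u)$. The vector $a\langle f_{-2}\rangle u$ is $a_{-2}u$ plus terms of lower weight. By $C_2$-cofiniteness, $U_R$ is therefore finitely generated modulo the vectors $a\langle f\rangle u$. So $\Phi$ has bounded pole order. Let $\Psi\in U^*$ be given by Proposition 3.3 in case (I).

**Step 2: the vector.** In $V\oplus(W\otimes\mathcal L)$, let $V^\sharp$ be the span of $W[x^{\pm1}]$ and the vectors $a^\sharp=a-Da\otimes\ell$. It is a subalgebra, because
$$a^\sharp_nb^\sharp=(a_nb)^\sharp-\sum_{j\ge1}(Da)_{n+j}b\otimes T^j\ell/j!.$$
It acts on $U\oplus V$: the element $w\otimes f$ acts by $f(1+z)\mathcal Y(w,z)$, with $\ell$ evaluated as $\log(1+z)$.

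By (3.9), $\theta=(\Psi,\chi)$ lies in the $V^\sharp$-module $\mathcal D(U\oplus V)$. The functionals vanishing on $V$ form the submodule $\mathcal D(U)$, on which $V^\sharp$ acts through $V$. All nonnegative modes send $\theta$ into $\mathcal D(U)$, since they kill $\chi$.

Put
$$\omega^\flat=\omega-T(Tv\otimes\ell)=\omega^\sharp-Tv\otimes x^{-1}\in V^\sharp.$$
Then $\omega^\flat_0a^\sharp=(Ta)^\sharp=T(a^\sharp)+Da\otimes x^{-1}$. Hence for $n\ge0$,
$$[\omega_0^\flat,a_n^\sharp]\theta=-n\,a^\sharp_{n-1}\theta+\delta_{n,0}\,\iota(Da).$$
Set $h=p(\omega^\flat_0\theta)$ and $c_n=p(a_n^\sharp\theta)$. Applying $p$ gives
$$Tc_n-a_nh=-nc_{n-1}+\delta_{n,0}Da.$$
Apply $(-T)^n/n!$ and sum over $n\geq0$. The terms involving the $c_n$ cancel, leaving
$$Da=-\sum_{n\ge0}\frac{(-T)^n}{n!}a_nh=h_0a.$$
With Lemma 2.1, this proves Theorem 1.1(1). ∎

## 5. The cocycle of an extension

In Sections 5–7, $E$ is a square-zero extension of $V$ by $W$.

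**Lemma 5.1.** *There is a weight-two lift $\tilde\omega\in E$ of $\omega$ with $\tilde\omega_0=T$ and $\tilde\omega_1=H$.*

*Proof.* Choose any weight-two lift. The derivation $T-\tilde\omega_0$ maps $E$ into $W$ and kills $W$. By Theorem 1.1(1) it equals $u_0$ with $u\in W_2$. Replace $\tilde\omega$ by $\tilde\omega+u$.

The commutator formula now shows that $H-\tilde\omega_1$ is a derivation. In the same way it equals $h_0$ with $h\in W_1$. Replace $\tilde\omega$ by $\tilde\omega-Th$. ∎

So $E$ has a bracket degree. Let $\mathcal N\subset E\otimes\mathcal O\otimes U$ be the graded $A$-submodule spanned by the elements
$$\mathbf 1\otimes f\otimes u,\qquad\big((T+H)a\otimes f+a\otimes f'\big)\otimes u,\tag{5.1}$$
$$\sum_j\big(a[j]b\otimes\phi_j^0\otimes u-a\otimes\phi^1_j\otimes b[j]u+b\otimes\phi_j^2\otimes a[j]u\big)\qquad(\phi\in\mathcal O^{(2)}).\tag{5.2}$$

**Lemma 5.2.** *There is an $A$-linear map $\psi:E\otimes\mathcal O\otimes U\to K$ that vanishes on $\mathcal N$ and equals $\Pi$ on $W\otimes\mathcal O\otimes U$.*

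*Proof.* Split $E=V\oplus W$ as a graded vector space. For $a\in E$, let $\sigma_a(x)$ be the block $V\to W$ of the operator $a(x)$ on $E$. Define
$$\psi_1(a,f,u)=\operatorname{CT}f\operatorname{tr}(u;\sigma_a(x)).$$
This map extends $\Pi_1$. It kills (5.1), because $\sigma_{\mathbf 1}=0$ and $\sigma_{(T+H)a}=x\partial_x\sigma_a$.

The block $V\to W$ of $a(x)b(y)$ is $a(x)\sigma_b(y)+\sigma_a(x)b(y)$. So the Jacobi identity in $E$, applied to each $q$-coefficient of $\phi$, gives
$$\sum_j\psi_1(a[j]b,\phi_j^0,u)=\operatorname{CT}\phi\operatorname{tr}\big(u;[\sigma_a(x),b(y)]-[\sigma_b(y),a(x)]\big).$$
By Lemma 3.1 the right side equals
$$\sum_j\psi_1(a,\phi_j^1,b[j]u)-\sum_j\psi_1(b,\phi_j^2,a[j]u).$$
Thus $\psi_1$ kills $\mathcal N$.

It follows that $\Pi_1$ kills the graded space $\mathcal N\cap(W\otimes\mathcal O\otimes U)$. By Proposition 3.2(1), so does $\Pi$. Injectivity of $K$ now gives $\psi$. ∎

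### A free cover

We next construct $F$ and $P$ so that $\psi$ comes from a functional on $P$.

Let $B=\mathbb C[t,Tt,T^2t,\dots]$, with $t$ of weight zero. Let $B_+$ be the ideal of polynomials without constant term. Regard the ideal $L=E\otimes B_+$ of $E\otimes B$ as a Lie conformal algebra. Setting $t=1$ and $T^it=0$ for $i>0$ gives a graded surjection $L\to E$.

The operator $T$ is injective on $B_+$. Looking at the component of highest $B$-weight shows that it is injective on $L$. The weights of $L$ are bounded below, so $L$ has a homogeneous $\mathbb C[T]$-basis $\{e\}$.

The Lie algebra $\mathfrak L$ of modes of $L$ has basis $\{e_n\}_{n\in\mathbb Z}$, with $\deg e_n=\operatorname{wt}e-n-1$. Let $F$ be the universal enveloping vertex algebra of $L$. Its modules are the $\mathfrak L$-modules in which each vector is killed by $e_n$ for $n\gg0$ [Pr]. There is a graded surjection $F\to E$, written $a\mapsto\tilde a$. Put $J=\ker(F\to V)$.

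Choose $d\ge0$ with $\deg e_0\ge-d$ for all $e$. Let $\mathfrak k\subset\mathfrak L$ be the subalgebra of degrees below $-d$, and let $P$ be the $\mathfrak L$-module induced from the trivial $\mathfrak k$-module. It is a graded $F$-module. Sending its generator to a lowest weight vector gives a surjection $P\to U$, which we make graded by shifting the grading of $P$. Let $N$ be its kernel. We are in case (II), with $\delta r=\tilde r$.

Let $\mathfrak g$ be the $R$-span of the elements $a\langle f\rangle$, for $a\in L$ and $f\in\mathcal O$, in the completed mode algebra $(L\otimes R((z)))/\operatorname{im}(T+\partial_z)$. It is a Lie algebra by (2.1). Since $((T+H)a)\langle f\rangle=-a\langle f'\rangle$, it is spanned by the elements
$$e\langle f_j\rangle=e_j+(\text{modes }e_n\text{ with }n>j),\qquad j\in\mathbb S.$$
Together with the $e_n\notin\mathfrak k$ for $n\notin\mathbb S$, they give a basis of $(\mathfrak L/\mathfrak k)_R$.

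Order this basis with the elements of $\mathfrak g$ first. By the Poincaré–Birkhoff–Witt theorem, the ordered monomials give an $R$-basis of $P_R$, and their highest-weight components give a basis of $P$. The monomials beginning with an element of $\mathfrak g$ span $\mathfrak gP_R$. This has two consequences.

**(P1)** $P_R$ is free over the enveloping algebra of $\mathfrak g$, and $P_R/\mathfrak gP_R$ is free over $R$.

**(P2)** An element of $\mathfrak gP_R$ whose components have weight at most $n$ is an $R$-combination of vectors $e\langle f_j\rangle m$ with $\deg e_j+\operatorname{wt}m\le n$.

**Lemma 5.3.** *There is an $R$-linear map $\Phi:P_R\to K$ such that, for all $a\in F$, $f\in\mathcal O$ and $m\in P$,*
$$a\langle f\rangle m\in\mathfrak gP_R,\qquad\Phi(a\langle f\rangle m)=\psi(\tilde a,f,\bar m).$$

*Proof.* By (5.1), the rule $a\langle f\rangle\otimes m\mapsto\psi(\tilde a,f,\bar m)$, for $a\in L$, defines a functional on $\mathfrak g_K\otimes_KP_K$. By (5.2) with $\phi=g(\xi)f(\eta)$, it kills the Chevalley–Eilenberg boundaries. By (P1), the Lie algebra homology $H_1(\mathfrak g_K,P_K)$ vanishes. So the functional factors through $\mathfrak g_KP_K$, and we extend it to $P_K$. This proves both assertions for $a\in L$. They also hold for $a=\mathbf 1$, since elements of $\mathcal O$ have no residue.

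Let $F^{(k)}$ be the span of the vectors obtained from $\mathbf 1$ by at most $k$ bracket modes of elements of $L$. Then $F^{(k+1)}=F^{(k)}+L[-1]F^{(k)}$, and $L[j]F^{(k)}\subset F^{(k)}$ for $j\ge0$.

Take $a\in L$, $b\in F^{(k)}$ and $\phi=f(\eta)\Omega$. Comparing (3.1) with (5.2) gives both assertions for $a[-1]b$ from those for $a$, $b$ and the $a[j]b$ with $j\ge0$. The lemma follows by induction on $k$. ∎

This $\Phi$ satisfies (3.8). It remains to bound its poles.

## 6. A finiteness theorem

Define graded subspaces $\mathcal S^0\subset\mathcal Z^0$ of $N$ by
$$\mathcal S^0=\sum_{a\in F,\,j\in\mathbb S}a_jN+\sum_{r\in J,\,j\in\mathbb S}r_jP,\qquad\mathcal Z^0=N\cap\sum_{a\in F,\,j\in\mathbb S}a_jP.$$

**Proposition 6.1.** *$\mathcal S^0$ and $\mathcal Z^0$ agree in all sufficiently large weights.*

*Proof.* For an $F$-module $M$, let $\mathcal D_\infty(M)$ consist of those $\theta\in M^*$ such that, for each $a$, $\theta\circ a_{-n}=0$ for $n\gg0$. By the commutator formula, this space is stable under composition with modes. It is a *right module*: the modes act on the right and satisfy the Jacobi identity, with all sums finite on each vector.

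A right $V$-module becomes a weak $V$-module, with the same $L(0)$, through the operators $Y(e^{zL(1)}(-z^{-2})^{L(0)}a,z^{-1})$. This is the calculation of [FHL, Theorem 5.2.1]. By regularity, $L(0)$ is therefore locally finite on every right $V$-module. In particular, as in [Li3],
$$\mathcal D_\infty(U)=U'.\tag{6.1}$$

**Step 1: extending functionals from $N$ to $P$.** Let $\mathcal E$ consist of those $\theta\in\mathcal D_\infty(N)$ such that, for each $r\in J$, $\theta(r_{-n}P)=0$ for $n\gg0$. It is a right $F$-module containing $\mathcal E_0=\mathcal D_\infty(P)|_N$.

For $\theta\in\mathcal E$ and $r\in J$, the functional $\theta\circ r_k$ is defined on all of $P$. The commutator formula shows that it lies in $\mathcal D_\infty(P)$. So $\mathcal E/\mathcal E_0$ is a right $V$-module.

Choose a weight-two lift $\omega'\in F$ of $\omega$. The operator $\Delta=H-\omega'_1$ maps $P$ into $N$, and
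$$[\Delta,a_n]=(Ha-\omega'_1a)_n+(Ta-\omega'_0a)_{n+1}.$$
Both vectors in parentheses lie in $J$. Hence $\theta\circ\Delta\in\mathcal D_\infty(P)$ for $\theta\in\mathcal E$. So $H$ acts on $\mathcal E/\mathcal E_0$ as $L(0)$, which is locally finite. Thus for every $\theta\in\mathcal E$ there is a nonzero polynomial $Q$ with $\theta\circ Q(H)\in\mathcal E_0$.

Suppose the proposition fails. Choose $\theta\in N^*$ that kills $\mathcal S^0$ and is nonzero on $\mathcal Z^0$ in arbitrarily large weights. Then $\theta\in\mathcal E$. Extend $\theta\circ Q(H)$ to $\Theta\in\mathcal D_\infty(P)$. This functional also kills $\mathcal S^0$ and is nonzero on $\mathcal Z^0$ in arbitrarily large weights.

**Step 2: the contradiction.** Choose $n_0$ with $V_n\subset C_2(V)$ for $n>n_0$. Lift a homogeneous basis of $V_{\le n_0}$ to homogeneous vectors $a^1,\dots,a^s\in F$.

For $j\in\mathbb S$, the functional $\Theta\circ a^i_j$ kills $N$. By (6.1) it is supported in finitely many weights. Only finitely many of these functionals are nonzero. So after setting $\Theta$ equal to zero below a large enough weight, we may assume that $\Theta\circ a_j^i=0$ for all $i$ and all $j\in\mathbb S$.

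Let
$$\mathcal A=\{a\in F:\Theta\circ a_j=0\text{ for all }j\in\mathbb S\}.$$
This space contains $J$ and the $a^i$, and it is stable under $T$.

Use the identity (3.1) for ordinary modes with $g_2=g_3=0$, taking
$$\phi=\eta^j\big((\xi-\eta)^{-1}-\xi^{-1}+\eta^{-1}\big),\qquad j\in\mathbb S.$$
All coefficients of $\phi$ involve only exponents in $\mathbb S$. So if $a$, $b$ and all $a_ib$ with $i\ge0$ lie in $\mathcal A$, then $a_{-1}b\in\mathcal A$.

For $n>n_0$, the space $V_n$ is spanned by $TV_{n-1}$ and by products $a_{-1}b$ of vectors of positive weight. Induction on weight gives $\mathcal A/J=V$. Thus $\Theta$ kills $\mathcal Z^0$, a contradiction. ∎

**Corollary 6.2.** *There is a functional of bounded pole order satisfying (3.8).*

*Proof.* Let $\mathcal S$ be the $R$-span of all $a\langle f\rangle N$ and $r\langle f\rangle P$, with $a\in F$ and $r\in J$. Let $\mathcal Z=N_R\cap\mathfrak gP_R$. By Lemma 5.3, $\mathcal S\subset\mathcal Z$.

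By (P2), the highest-weight component of an element of $\mathcal Z$ lies in $\mathcal Z^0_R$. If its weight is large, it lies in $\mathcal S_R^0$ by Proposition 6.1. Replacing each $a_j$ by $a\langle f_j\rangle$ then gives an element of $\mathcal S$ with the same highest-weight component. So every class in $\mathcal Z/\mathcal S$ has a representative whose weights are below a fixed bound.

By (P2), such a representative is a combination of vectors $e\langle f_j\rangle m$ with $\operatorname{wt}e-j+\operatorname{wt}m$ bounded above. Modulo $\mathcal S$, these vectors depend only on $j$ and on the images of $e$ in $V$ and of $m$ in $U$. They therefore span a finitely generated $R$-module. Hence $\mathcal Z/\mathcal S$ is finitely generated.

The functional $\Phi$ of Lemma 5.3 maps $\mathcal S$ into $q^{-k_0}R$. So it maps $\mathcal Z$ into $q^{-k}R$ for some $k$.

The module $P_R/\mathcal Z$ embeds in $U_R\oplus P_R/\mathfrak gP_R$, so it is torsion-free by (P1). Lift a basis of $P_R/(\mathcal Z+qP_R)$, and let $C$ be the $R$-span of the lifts. Then $P_R/q^n=\mathcal Z/q^n\oplus C/q^n$ for all $n$. Extend $q^k\Phi|_{\mathcal Z}$ modulo $q^n$ by zero on $C$, pass to the limit, and divide by $q^k$. The resulting map $P_R\to q^{-k}R$ agrees with $\Phi$ on $\mathcal S$, so it satisfies (3.8). ∎

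## 7. Proof of Theorem 1.1(2)

For $r\in J$ define $\mathcal X(r,z):P\to(N\oplus V)((z))$ by
$$\mathcal X(r,z)m=\big(Y(r,z)m,\ -\log(1+z)\,\mathcal Y(\tilde r,z)\bar m\big).$$
It satisfies the Jacobi identity. Let $\mathcal Q\subset\mathcal D(N)\oplus\mathcal D(V)$ and $\mathcal X^*$ be as in Lemma 2.2. By Corollary 6.2 and Proposition 3.3, $\mathcal Q$ contains an element with second component $\chi$.

Define $\operatorname{res}:\mathcal D(P)\to\mathcal Q$ by $\operatorname{res}\mu=(\mu|_N,0)$. Its kernel is $\mathcal D(U)$. The definitions give
$$\mathcal X^*(r,x)\operatorname{res}\mu=Y^*(r,x)\mu,\qquad\operatorname{res}\mathcal X^*(r,x)\theta=Y^*(r,x)\theta.\tag{7.1}$$
By the second identity, $\mathcal Q/\operatorname{res}\mathcal D(P)$ is a $V$-module. By regularity, its map to $\mathcal D(V)$ splits over the image. So we can choose $\theta\in\mathcal Q$ with second component $\chi$ and
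$$a_n\theta\in\operatorname{res}\mathcal D(P)\qquad(a\in F,\ n\ge0).\tag{7.2}$$

Consider the derivation $\theta_0:F\to\mathcal Q[T]$, given by $\theta_0a=\sum_{j\ge0}(-1)^{j+1}\frac{T^j}{j!}a_j\theta$. The preimage of its graph,
$$\hat F=\{(a,\mu)\in F\oplus\mathcal D(P)[T]:\operatorname{res}\mu=\theta_0a\},$$
is a vertex algebra. By (7.2) it maps onto $F$, with kernel $\mathcal D(U)[T]$. For $r\in J$ put
$$\kappa(r)=\operatorname{Res}_xe^{xT}\mathcal X^*(r,-x)\theta,\qquad\hat r=(r,\kappa(r)).$$
By (7.1), $\hat r\in\hat F$.

**Lemma 7.1.** *For $(a,\mu)\in\hat F$, $r\in J$ and $n\in\mathbb Z$,*
$$(a,\mu)_n\hat r=\widehat{a_nr},\qquad T\hat r=\widehat{Tr}+\iota(\tilde r).$$

*Proof.* Write $\mu=\sum_j(-1)^{j+1}T^j\mu_j/j!$, so that $\operatorname{res}\mu_j=a_j\theta$. The Jacobi identity gives
$$\mathcal X^*(a_nr,y)=\operatorname{Res}_x\big((x-y)^nY^*(a,x)\mathcal X^*(r,y)-(-y+x)^n\mathcal X^*(r,y)Y^*(a,x)\big).$$
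Apply this to $\theta$ and multiply by $e^{-yT}$. Using $e^{-yT}Y^*(a,x)=Y^*(a,x-y)e^{-yT}$ and (7.1), we get
$$e^{-yT}\mathcal X^*(a_nr,y)\theta=a_ne^{-yT}\mathcal X^*(r,y)\theta-\sum_{j\ge0}\binom nj(-y)^{n-j}e^{-yT}Y^*(r,y)\mu_j.$$
Put $y=-x$ and take the residue in $x$. This gives
$$\kappa(a_nr)=a_n\kappa(r)-\sum_j\binom nj(\mu_j)_{n-j}r.$$
The last term, with its sign, is the $n$-th product of $\mu$ with $r$. This is the first identity.

Differentiating the logarithm in $\mathcal X$ gives
$$\mathcal X^*(Tr,x)\theta=\partial_x\mathcal X^*(r,x)\theta+x^{-1}\mathcal Y^*(\tilde r,x)\chi.$$
Integration by parts then gives $\kappa(Tr)=T\kappa(r)-\iota(\tilde r)$, which is the second identity. ∎

Let $I=\ker(F\to E)$. By Lemma 7.1, $\hat I=\{\hat r:r\in I\}$ is an ideal of $\hat F$. Extend $p$ to a map of $T$-modules $p':\mathcal D(U)[T]\to W$, and put
$$\hat E=\hat F/(\hat I+\ker p').$$
This algebra maps onto $E$. The kernel $\hat W$ is identified with $W$ by $p'$. On $\hat W$ the algebra acts through $V$, and $T$ acts as $L(-1)$.

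Lift the vector $\tilde\omega$ of Lemma 5.1 to $\hat\omega\in\hat E$, and consider the derivation
$$\partial=T-\hat\omega_0$$
of $\hat E$. It induces zero on $E$, and it kills $\hat W$. So it defines a derivation $\partial:E\to\hat W\cong W$.

Let $\omega'\in F$ be the first component of a representative of $\hat\omega$. For $r\in J$ we have $Tr-\omega'_0r\in I$. So Lemma 7.1 gives $\partial\tilde r=p\iota(\tilde r)=\tilde r$. Thus $\partial$ restricts to the identity on $W\subset E$.

The degree-zero component of $\partial$ is again a derivation that restricts to the identity on $W$. Its kernel is a graded vertex subalgebra of $E$ mapping isomorphically onto $V$. This proves Theorem 1.1(2). ∎

## 8. Proofs of the corollaries

**Proof of Corollaries 1.2 and 1.3.** In Corollary 1.3 put $V=E/J$. Given a section $V\to E/J^k$, pull back $E/J^{k+1}$ along it. The result is a square-zero extension of $V$ by the ordinary module $J^k/J^{k+1}$. It splits by Theorem 1.1(2), so the section lifts. Induction gives a section $V\to E$.

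Two sections that agree modulo $J^k$ differ modulo $J^{k+1}$ by a derivation of degree zero. By Theorem 1.1(1), applying some $\exp(h_0)$ with $h\in(J^k)_1$ makes them agree modulo $J^{k+1}$. This proves Corollary 1.3.

A deformation over a local Artinian algebra $(\Lambda,\mathfrak m)$ is a graded vertex algebra $E$ over $\Lambda$, with free weight spaces and $E/\mathfrak mE=V$. Each $\mathfrak m^kE/\mathfrak m^{k+1}E$ is a direct sum of copies of $V$. So the same induction gives a section, without self-duality. By Nakayama's lemma, its $\Lambda$-linear extension $V\otimes\Lambda\to E$ is an isomorphism. ∎

**Proof of Corollary 1.4.** Choose $d\ge2$ such that $V_{\le d}$ strongly generates $V$. Choose a homogeneous basis of $V$ containing $\mathbf 1$. The structure constants of all products $V_i\times V_j\to V_k$ with $i,j,k\le2d$ form a point $s$ of an affine space over $\mathbb Q$. The group $\mathsf G=\prod_{i\le2d}GL(V_i)$ acts on this space by change of basis.

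Let $\partial$ be a derivation of the field $\mathbb C$. Applying $\lambda\mapsto\lambda+\varepsilon\,\partial\lambda$ to all structure constants of $V$ gives a first-order deformation. It is trivial by Corollary 1.2, so $\partial s$ is tangent to the orbit $\mathsf Gs$.

Let $X$ be the Zariski closure of $s$ over $\overline{\mathbb Q}$. Every $\overline{\mathbb Q}$-derivation $\overline{\mathbb Q}[s]\to\mathbb C$ extends to $\mathbb C$. So the vectors $\partial s$ fill the tangent space of $X$ at its generic point $s$. The action map on $\mathsf G\times X$ therefore has generic rank $\dim\mathsf Gs$.

It follows that $\mathsf Gs$ is open and dense in the irreducible variety $\overline{\mathsf GX}$, which is defined over $\overline{\mathbb Q}$. So the orbit contains a $\overline{\mathbb Q}$-point. After a change of basis, all coordinates of $s$ lie in a number field $\Bbbk$.

The vectors $\mathbf 1$ and $\omega$ are then $\Bbbk$-rational, being unique solutions of linear equations over $\Bbbk$. For $\omega$ the equations are $\omega_0a=Ta$ and $\omega_1a=Ha$ for $a\in V_{\le d}$. The difference $u$ of two solutions has $u_0=u_1=0$ on $V$, so $u\in T^2V_0=0$ by Lemma 2.1.

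Consider words $a^1_{n_1}\cdots a^r_{n_r}\mathbf 1$ in the basis vectors of positive weight in $V_{\le d}$. For two such vectors and $j\ge0$, the product $a_jb$ lies in $V_{<2d}$. By strong generation it is a $\Bbbk$-combination of words with only negative modes, and this combination can be computed from $s$.

So a commutator of two modes can be replaced by words in which the sum of the weights of the generators is smaller. By induction on that sum, every word reduces to a $\Bbbk$-combination of words with only negative modes, by a procedure depending only on $s$. Hence the value of $\chi$ on every word lies in $\Bbbk$ and is determined by $s$.

Since $V$ is simple, a vector $v$ is zero exactly when $\chi$ vanishes on all vectors obtained from $v$ by applying modes of the generators. So the linear relations among words are defined over $\Bbbk$ and determined by $s$. The $\Bbbk$-span of the words is therefore a $\Bbbk$-form of $V$, and $s$ determines $V$ up to isomorphism. There are only countably many finite tuples of algebraic numbers. ∎
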